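# A 4.65-approximation for fair k-means in every dimension, via a 2.65-approximation for Euclidean k-means

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheng, Mo, Song and Ding turn a ρ-approximation for Euclidean k-means into a (2ρ+1+ε)-approximation for fractional fair k-means. They ask whether this ratio can be lowered in arbitrary dimension. With the best known ρ = 11/3+ε, it is 25/3+ε ≈ 8.33. We improve both ingredients. First, a single convex quadratic program gives the ratio ρ+2. Second, we give a deterministic polynomial-time 2.65-approximation for Euclidean k-means. Together these give a 4.65-approximation for fractional fair k-means and for k-sparse Wasserstein barycenters when the dimension is part of the input.

## 1. Introduction

### The problem

The input consists of:

- points $p_1,\dots,p_n\in\mathbb Q^d$ with positive rational weights $w=(w_1,\dots,w_n)$;
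- an integer $k\ge1$;
- a cone $\mathcal K\subseteq\mathbb R^n_{\ge0}$, given by a list of rational homogeneous linear inequalities.

A *cluster* is a vector $z\in\mathcal K$, where $z_i$ is the mass of $p_i$ in the cluster. A *solution* consists of at most $k$ clusters $z^a$ with $\sum_a z^a=w$, together with centers $s_a\in\mathbb R^d$. Its cost is $\sum_{a,i}z^a_i\|p_i-s_a\|^2$. A solution exists exactly when $w\in\mathcal K$, which we assume. The optimal cost is $\mathrm{OPT}_{\rm frac}$.

This is *k-means with homogeneous cluster constraints* [1]. It contains three problems.

- **Weighted k-means:** $\mathcal K=\mathbb R^n_{\ge 0}$.
- **Fractional fair k-means:** each of several possibly overlapping groups must make up a fraction of every cluster that lies between given bounds.
- **k-sparse Wasserstein barycenters:** the points are the atoms of the input distributions, and within each cluster all distributions contribute the same mass. This correspondence preserves approximation ratios [1].

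### Previous results

Given a ρ-approximation for weighted k-means, the ratio for fair k-means was improved from $(2+\sqrt\rho)^2$ [3] to $4\rho+1+\varepsilon$ [2], and then to $2\rho+1+\varepsilon$ by Cheng, Mo, Song and Ding [1]. In arbitrary dimension, the last reduction solves linear programs of size $n^{O(\rho/\varepsilon)}$. The same paper proves that every ratio below 3 is NP-hard, even on the line.

For Euclidean k-means in arbitrary dimension, the recent ratios are $4+\varepsilon$ [5, 8], then $3+\ln2+\varepsilon$ [7], and then $11/3+\varepsilon$ by Byrka, Guo, Hu, Li, Shin, Vajanopath, Wan and Wang [6]. To our knowledge, the best previous ratio for fair k-means and for k-sparse barycenters is therefore $25/3+\varepsilon$.

### New results

**Theorem 1.** Let $\rho\ge1$ be rational. One can compute a solution of cost at most $(\rho+2)\,\mathrm{OPT}_{\rm frac}$ by solving one convex quadratic program with $n^2$ variables and calling a ρ-approximation for weighted k-means once, on $n$ points in $\mathbb R^d$. Apart from that call, the algorithm is deterministic and runs in polynomial time.

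**Theorem 2.** Weighted Euclidean k-means has a deterministic polynomial-time 2.65-approximation, with $k$ and $d$ part of the input.

**Corollary 3.** Fractional fair k-means, k-sparse Wasserstein barycenters, and k-means with homogeneous cluster constraints have deterministic polynomial-time 4.65-approximations in arbitrary dimension. The output has at most $k$ centers and satisfies all constraints exactly.

| | Best previous | This paper |
|---|---|---|
| Fair k-means from a ρ-approximation | $2\rho+1+\varepsilon$ [1] | $\rho+2$ |
| Variables in that reduction | $n^{O(\rho/\varepsilon)}$ [1] | $n^2$ |
| Euclidean k-means | $11/3+\varepsilon$, randomized [6] | 2.65, deterministic |
| Fair k-means, k-sparse barycenters | $25/3+\varepsilon$ [1, 6] | 4.65 |

On the line, weighted k-means is solved exactly by dynamic programming, so Theorem 1 attains the hardness threshold 3 with no ε. In particular, the constant 2 in Theorem 1 cannot be lowered unless P = NP.

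For fair k-means with unit weights, the rounding of [3] applies as in [1]. It makes the assignment integral without increasing the cost, at an additive violation of at most $4\Delta+3$ when each point lies in at most Δ groups.

We do not close the gap between 3 and 4.65, and the polynomial in Theorem 2 has very large degree.

### Ideas and credit

Theorem 1 merges small fair clusters, as in [2, 4], and uses a drift penalty adapted from [1]. The new step is to build one small fair cluster for each input point and to cluster the centroids of these $n$ clusters.

Theorem 2 uses the iterative rounding framework and potential of Byrka et al. [5], in which opening one fractional facility closes others. We also use the idea that a client keeps its cheap fractional facilities after an opening [6, 9], and the idea of splitting moves that close too much mass [6].

The main new ingredient is the closing rule. In [5], a facility is closed by the nearest unit of fractional openings. Here it is closed by the openings that *hurt its own clients least*. Lemma 4 shows that this nearly halves the pointwise worst-case bound on the loss.

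The removal of surplus centers in Section 5 is a stability argument in the tradition of [10, 11], combined with reverse greedy deletion [12]. We prove it in full.

### Conventions

Write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$. For a weighted point set $P$, let $\operatorname{cost}(S)=\sum_{p\in P} w_p\operatorname{dist}(p,S)^2$. If masses $m_p$ have total $W$ and centroid $g$, the *centroid identity* says
$$\sum_p m_p\|p-s\|^2=\sum_p m_p\|p-g\|^2+W\|g-s\|^2 .$$

We use two standard algorithmic results.

- Rational convex quadratic programs can be solved exactly in polynomial time [14].
- Weighted k-means has a deterministic polynomial-time Λ-approximation for an absolute constant Λ. One example is single-swap local search over the input points [15].

## 2. The reduction: proof of Theorem 1

Let $\mathcal M$ be the polytope of nonnegative $n\times n$ matrices whose row sums and column sums are both given by $w$, and whose rows all lie in $\mathcal K$. For $M\in\mathcal M$, let $q_i=w_i^{-1}\sum_jM_{ij}p_j$ be the centroid of row $i$, and put
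$$D(M)=\sum_{i,j}M_{ij}\|p_i-p_j\|^2,\qquad Q(M)=\sum_iw_i\|q_i-p_i\|^2 .$$

**Algorithm.**

1. Find $M\in\mathcal M$ minimizing the convex quadratic function $D+\rho Q$.
2. Run the ρ-approximation on the points $q_i$ with weights $w_i$, obtaining a center set $S$.
3. Assign the whole of row $i$ to a center $s(i)\in S$ nearest to $q_i$.

Each resulting cluster is a sum of rows, so it lies in $\mathcal K$. The clusters sum to $w$ because the column sums of $M$ are $w$. Applying the centroid identity to row $i$ twice gives
$$\sum_jM_{ij}\|p_j-s(i)\|^2=\sum_jM_{ij}\|p_j-p_i\|^2-w_i\|q_i-p_i\|^2+w_i\|q_i-s(i)\|^2. \tag{1}$$

Take an optimal solution, with nonzero clusters $z^a$ of total masses $W_a$ and with centers at their centroids $g_a$. Let $C=\mathrm{OPT}_{\rm frac}$ and
$$G=\sum_{a,i}z_i^a\|q_i-g_a\|^2 .$$
The k-means optimum of the weighted points $q_i$ is at most $G$. Summing (1) over $i$ shows that the output costs at most
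$$D(M)-Q(M)+\rho G. \tag{2}$$

Define $M^*_{ij}=\sum_a z^a_iz^a_j/W_a$. Its row and column sums are $w$, and each row is a nonnegative combination of the $z^a$. So $M^*\in\mathcal M$, and in particular $\mathcal M$ is nonempty. By the centroid identity, $D(M^*)=2C$. The row centroids of $M^*$ are $q_i^*=w_i^{-1}\sum_a z_i^ag_a$.

The derivative of $D+\rho Q$ at $M$ in the direction $M^*-M$ is nonnegative. This says
$$D(M)+\rho\sum_{a,i}z_i^a\cdot 2\langle q_i-p_i,\;q_i-g_a\rangle\le 2C .$$
Since
$$2\langle q_i-p_i,q_i-g_a\rangle=\|q_i-p_i\|^2+\|q_i-g_a\|^2-\|p_i-g_a\|^2,$$
we obtain
$$D(M)+\rho Q(M)+\rho G\le(\rho+2)\,C .$$
As $Q(M)\ge0$, the bound (2) is at most $(\rho+2)C$. ∎

## 3. The geometric lemma

This section describes the situation of one fractional facility. It has a finite set $C$ of clients. Client $p$ has a weight $m_p>0$, a position $z_p\in\mathbb R^d$ and a cap $\beta_p\ge0$.

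A *bump* with center $o\in\mathbb R^d$ and height $R\ge0$ is the function
$$c_p=R-\|z_p-o\|^2\qquad(p\in C).$$
Put
$$B=\sum_pm_p\beta_p,\qquad H(c)=\sum_pm_p\min(\beta_p,c_p^+)\in[0,B],\qquad \zeta=\frac{20}{39}.$$

In Section 4, $H(c)$ will be the loss from closing this facility when a given other facility opens, and $B$ the loss from closing it when nothing opens. A single client can lose as much as $R$. The next two lemmas show that, once the other terms are accounted for, it is enough to charge $\zeta R$.

**Lemma 4 (prices).** For every $f\in[0,B]$ there are prices $\mu_p\in[0,\beta_p]$ with $\sum_pm_p\mu_p=f$ such that, for every bump $c$ of height $R$ and every $\theta\in[0,1]^C$,
$$\sum_pm_p\Big[\theta_p\big(\mu_p-c_p^+-\zeta R\big)-(1-\theta_p)\,c_p^-\Big]\le\big(f-H(c)\big)^+ . \tag{3}$$

*Proof.* If $f=0$, take $\mu=0$. Assume $f>0$.

**Step 1: the prices.** For a point $g$ and a radius $r\ge0$, let $\hat z_p$ be the projection of $z_p-g$ onto the closed ball of radius $r$ about the origin. Define
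$$\nu_p=2r^2-\|\hat z_p\|^2\in[r^2,2r^2],\qquad \mu_p=\min(\beta_p,\nu_p).$$
We claim that there are $g$, $r>0$ and $\ell\in[0,1]^C$ with
$$\sum_pm_p\mu_p=f,\qquad \mu_p=\ell_p\nu_p+(1-\ell_p)\beta_p\ \ (p\in C),\qquad \sum_pm_p\ell_p\hat z_p=0. \tag{4}$$
The last condition makes $g$ a Huber center [16] of the uncapped clients.

Let $\bar r=\max_p\sqrt{\beta_p}>0$, and let $\Pi_J$ denote projection onto an interval $J$. On the compact convex set $\operatorname{conv}\{z_p\}\times[0,\bar r]\times[0,1]^C$, consider the continuous map
$$g\mapsto g+\frac{\sum_pm_p\ell_p\hat z_p}{\sum_pm_p},\qquad r\mapsto\Pi_{[0,\bar r]}\Big(r+f-\sum_pm_p\mu_p\Big),\qquad \ell_p\mapsto\Pi_{[0,1]}(\ell_p+\beta_p-\nu_p).$$
Each $\hat z_p$ is $z_p-g$ multiplied by a number in $[0,1]$, so the new $g$ stays in the convex hull. By Brouwer's theorem the map has a fixed point.

At a fixed point the third condition of (4) holds. The second holds because $\ell_p=1$ when $\nu_p<\beta_p$, and $\ell_p=0$ when $\nu_p>\beta_p$. The quantity $f-\sum_p m_p\mu_p$ equals $f>0$ when $r=0$, and equals $f-B\le0$ when $r=\bar r$. Hence at a fixed point it vanishes, and $r>0$. This proves the claim.

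Translate so that $g=0$. Divide all lengths by $r$, and divide all caps, prices, heights and $f$ by $r^2$. We may thus assume $r=1$, so that $\|\hat z_p\|\le1$ and $\nu_p=2-\|\hat z_p\|^2$.

**Step 2: reducing (3).** Fix the bump and θ. Put $h=\zeta R\ge R/2$ and
$$X=\sum_pm_p\theta_p(\mu_p-c_p^+-h),\qquad I=\sum_pm_p\theta_p .$$
If $X\le0$, then (3) is immediate. Assume $X>0$, so that $I>0$.

Subtract $f-H(c)=\sum_pm_p\big(\mu_p-\min(\beta_p,c_p^+)\big)$ from the left side of (3). Since $\min(\beta_p,c_p^+)-c_p^-=\min(\beta_p,c_p)$, the difference equals
$$\sum_pm_p\Big[\theta_p\big(\min(\beta_p,c_p^+)-c_p^+-h\big)+(1-\theta_p)\big(\min(\beta_p,c_p)-\mu_p\big)\Big].$$
We have $\min(\beta_p,c_p)\le\ell_pc_p+(1-\ell_p)\beta_p$, so (4) gives $\min(\beta_p,c_p)-\mu_p\le\ell_p(c_p-\nu_p)$. It therefore suffices to prove
$$Y:=\sum_pm_p(1-\theta_p)\,\ell_p\,(c_p-\nu_p)\le hI. \tag{5}$$

**Step 3: a linear upper bound on $c_p-\nu_p$.** Write $o=\omega e$ with $\omega\ge0$ and $\|e\|=1$. Put $t_p=\max(1,\|z_p\|)$ and $\gamma_p=\langle\hat z_p,e\rangle\in[-1,1]$. Then $z_p=t_p\hat z_p$, and in both cases $\|z_p\|\le1$ and $\|z_p\|>1$ we have
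$$\begin{aligned}c_p-\nu_p&=R-1-(t_p^2+\omega^2-2t_p\omega\gamma_p)\\&=R-1-\tfrac{1-\gamma_p}2(t_p+\omega)^2-\tfrac{1+\gamma_p}2(t_p-\omega)^2\\&\le R-1-\tfrac{1-\gamma_p}2(1+\omega)^2-\tfrac{1+\gamma_p}2\big((1-\omega)^+\big)^2 .\end{aligned}$$
The last line is $E+S\gamma_p$, where
$$E=R-2-\omega^2+\tfrac12\big((\omega-1)^+\big)^2,\qquad S=\tfrac12(1+\omega)^2-\tfrac12\big((1-\omega)^+\big)^2\ge0 .$$
Evaluating that line at $\gamma_p=1$ shows that $E+S\le R-1$.

**Step 4: $E<0$.** Since $X>0$ and $\mu\le\nu$, some client $q$ satisfies $\nu_q>R/2+c_q^+$.

If $\|z_q\|\ge1$, then $\nu_q=1$. So $R<2$, and $E\le R-2<0$.

If $\|z_q\|<1$, we use $c_q^+\ge c_q/2$ to get $2-\|z_q\|^2>R-\frac12\|z_q-o\|^2$. By the parallelogram law,
$$R-2<\tfrac12\|z_q-o\|^2-\|z_q\|^2=\omega^2-\tfrac12\|z_q+o\|^2\le\omega^2-\tfrac12\big((\omega-1)^+\big)^2 .$$
So again $E<0$.

**Step 5: conclusion.** By (4),
$$v:=\sum_pm_p(1-\theta_p)\ell_p\hat z_p=-\sum_pm_p\theta_p\ell_p\hat z_p .$$
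The first expression gives $\|v\|\le W:=\sum_pm_p(1-\theta_p)\ell_p$. The second, with Cauchy–Schwarz, gives $\|v\|\le\tau I$, where
$$\tau=\Big(I^{-1}\sum_pm_p\theta_p\|\hat z_p\|^2\Big)^{1/2}.$$
By Steps 3 and 4,
$$Y\le EW+S\langle v,e\rangle\le(E+S)\|v\|\le(R-1)^+\,\tau I .$$
This proves (5) if $R\le1$ or $\tau=0$.

Otherwise $h,\tau>0$. From $0<X\le I(2-\tau^2-h)$ we get $h+\tau^2<2$. The AM–GM inequality gives
$$\frac1h+0.7h\ge2\sqrt{0.7}>1.673,\qquad \frac1{2\tau}+\frac1{2\tau}+0.7\tau^2\ge3\sqrt[3]{0.175}>1.677 ,$$
where the strict inequalities hold because $1.673^2<2.8$ and $0.559^3<0.175$. Adding these,
$$\frac1h+\frac1\tau>3.35-1.4=\frac{39}{20}=\frac Rh .$$
Hence $(R-1)\tau<h$, and (5) follows. ∎

The prices are used only in the analysis. The algorithm needs only the greedy rule of the next lemma.

**Lemma 5 (closing rates).** Consider finitely many bumps $c_{\cdot j}$ with heights $R_j$, and let $H_j=H(c_{\cdot j})$. Let $y_j>0$, $0\le x_{pj}\le y_j$, $u_p\ge0$ and $\sigma\ge0$ satisfy $u_p+\sum_jx_{pj}\ge\sigma$ for all $p\in C$.

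Regard each $j$ as an item with capacity $y_j$ and unit cost $H_j$. Add an item 0 with unlimited capacity and unit cost $B$. Take a total amount σ, cheapest items first, and let $\kappa_j$ and $\kappa_0$ be the amounts taken. Then
$$\kappa_0B+\sum_j\kappa_jH_j\le\sum_pm_p\Big[u_p\beta_p+\sum_jy_jc_{pj}^-+\sum_jx_{pj}\big(c_{pj}+\zeta R_j\big)\Big]. \tag{6}$$

*Proof.* Let $f\in[0,B]$ be the unit cost of the last item used, with $f=0$ if $\sigma=0$. Every item cheaper than $f$ is used fully. So the left side of (6) equals $\sigma f-\sum_jy_j(f-H_j)^+$.

With the prices of Lemma 4,
$$\sigma f=\sigma\sum_p m_p\mu_p\le\sum_pm_pu_p\beta_p+\sum_j\sum_pm_px_{pj}\mu_p .$$
For each $j$, apply (3) with $\theta_p=x_{pj}/y_j$ and multiply by $y_j$:
$$\sum_pm_px_{pj}\mu_p-y_j(f-H_j)^+\le\sum_pm_p\big[x_{pj}(c_{pj}^++\zeta R_j)+(y_j-x_{pj})c_{pj}^-\big].$$
Summing over $j$ and using $c^+-c^-=c$ gives (6). ∎

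## 4. Rounding the k-means LP

Fix $\alpha=2.649$. Since $(\alpha-1)^2>2.719>2.717>2\zeta\alpha$, we have
$$\frac{2\zeta\alpha}{\alpha-1}\le\alpha-1 . \tag{7}$$

Let $P$ be a weighted point set, let $F\subset\mathbb Q^d$ be a finite set of facilities, and write $d_{pi}=\|p-i\|^2$. The standard LP constraints are
$$\sum_{i\in F}x_{pi}=1,\qquad 0\le x_{pi}\le y_i\le1 . \tag{8}$$

**Theorem 6.** Let $(x,y)$ be a rational solution of (8). Put $L=\sum_{p,i}w_px_{pi}d_{pi}$ and $V_0=\sum_iy_i(1-y_i)$. For every rational $\delta\in(0,1]$, a deterministic polynomial-time algorithm finds a nonempty set $O\subseteq F$ with
$$\operatorname{cost}(O)\le(\alpha+\delta)L,\qquad |O|\le\sum_iy_i+\delta V_0+33\,\delta^{-4}.$$

If $L=0$ or $V_0=0$, the set $\{i:y_i=1\}$ works. Assume from now on that both are positive.

### 4.1 States and the potential

The numbers $x$ and $y$ never change. A *state* consists of a set $O$ of open facilities and a disjoint set $A$ of live facilities. Initially $O$ contains one arbitrary facility, and $A$ contains all other facilities with $y_i>0$.

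Let $b_p=\min_{i\in O}d_{pi}$. Give the pair $(p,i)$ the *value*
$$\phi_{pi}=\begin{cases}\min(b_p,\alpha d_{pi})&\text{if } i\in A,\\ b_p&\text{if } i\notin A,\end{cases}$$
and define the potential
$$\Phi=\sum_{p,i}w_px_{pi}\phi_{pi}.$$
Initially $\Phi\le\alpha L$. When $A=\emptyset$, we have $\Phi=\operatorname{cost}(O)$.

Define
$$A_p=\{i\in A:\ x_{pi}>0,\ \alpha d_{pi}<b_p\},\qquad u_p=1-\sum_{i\in A_p}x_{pi}.$$
Call a pair $(p,i)$ with $x_{pi}>0$ *active* if $i\in A_p$, and *inactive* otherwise. An active pair has value $\alpha d_{pi}$. The inactive pairs of $p$ have value $b_p$ and total $x$-mass $u_p$.

### 4.2 Moves

Fix $i\in A$. We use Section 3 with the clients $C_i=\{p:i\in A_p\}$ and the data
$$m_p=w_px_{pi},\qquad z_p=\sqrt{\alpha-1}\,(p-i),\qquad \beta_{pi}=b_p-\alpha d_{pi}>0 .$$
For $j\in A$, let $c_{pij}=d_{pj}-\alpha d_{pi}$. Completing the square gives
$$c_{pij}=R_{ij}-\Big\|z_p-\frac{i-j}{\sqrt{\alpha-1}}\Big\|^2,\qquad R_{ij}=\frac{\alpha}{\alpha-1}\|i-j\|^2 .$$
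So $p\mapsto c_{pij}$ is a bump of height $R_{ij}$.

Apply Lemma 5 to the bumps $j\in A\setminus\{i\}$, with capacities $y_j$, with the numbers $x_{pj}\mathbf 1[j\in A_p]$ and $u_p$, and with $\sigma=1-y_i$. Its hypothesis holds because
$$u_p+\sum_{j\in A_p\setminus\{i\}}x_{pj}=1-x_{pi}\ge1-y_i .$$
Denote the unit costs by $H_{ij}$ and $B_i$, and the resulting amounts by $\kappa_{ij}\le y_j$ and $\kappa_{i0}$. These are rational numbers computable in polynomial time, and
$$\kappa_{i0}+\sum_{j\in A\setminus\{i\}}\kappa_{ij}=1-y_i . \tag{9}$$

Set $J=8/\delta^2\ge 8$. For $j\in A$ put
$$K_j=\sum_{i\in A\setminus\{j\}}y_i\kappa_{ij},\qquad \lambda_j=y_j+K_j/J .$$
There are two kinds of moves, and each move has a *rate*.

- **Open $j\in A$**, with rate $\lambda_j$. Move $j$ from $A$ to $O$. Then close each other $i\in A$, that is, delete it from $A$, independently with probability $\kappa_{ij}/\lambda_j\le 1$.
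- **Close $i\in A$ alone**, with rate $\kappa_{i0}$.

For a quantity ξ determined by the outcome of a move, define its *drift* by
$$\mathcal D[\xi]=\sum_{\text{moves}}\text{rate}\cdot\mathbb E[\xi\mid\text{move}].$$
We write Δ for the change of a quantity during a move.

### 4.3 The connection cost

**Lemma 7.** $\mathcal D[\Delta\Phi]\le0$.

*Proof.* After $j$ opens, every pair of $p$ has value at most $\min(b_p,d_{pj})$.

*Inactive pairs.* Their values never increase. For $i\in A_p$, opening $i$ has rate at least $x_{pi}$, and it lowers their values by at least $b_p-d_{pi}\ge\beta_{pi}$. So the inactive pairs of $p$ contribute at most
$$-w_pu_p\sum_{i\in A_p}x_{pi}\beta_{pi}$$
to the drift.

*Active pairs.* Consider an active pair $(p,i)$.

- If $j$ opens and $c_{pij}\le0$, the value falls by at least $c_{pij}^-$. This case includes $j=i$.
- If $j$ opens and $c_{pij}>0$, the value does not rise unless $i$ is closed. In that event it rises by $\min(\beta_{pi},c_{pij})$.
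- If $i$ is closed alone, the value rises by $\beta_{pi}$.
- If another facility is closed alone, the value is unchanged.

Facility $j$ opens at rate $\lambda_j\ge y_j$, and it closes $i$ at rate exactly $\kappa_{ij}$. Grouping all contributions by $i$ gives
$$\mathcal D[\Delta\Phi]\le\sum_{i\in A}\Big\{\kappa_{i0}B_i+\sum_{j\in A\setminus\{i\}}\kappa_{ij}H_{ij}-\sum_{p\in C_i}w_px_{pi}\Big(u_p\beta_{pi}+\sum_{j\in A}y_jc_{pij}^-\Big)\Big\}.$$
Now apply (6). For the term $j=i$, use $-y_ic_{pii}^-\le x_{pi}c_{pii}$ and $R_{ii}=0$. We obtain
$$\mathcal D[\Delta\Phi]\le\sum_pw_p\sum_{i,j\in A_p}x_{pi}x_{pj}\Big(d_{pj}-\alpha d_{pi}+\frac{\zeta\alpha}{\alpha-1}\|i-j\|^2\Big).$$

Fix $p$, and let $s=\sum_{i\in A_p}x_{pi}$ and $a=\sum_{i\in A_p}x_{pi}d_{pi}$. Then
$$\sum_{i,j\in A_p}x_{pi}x_{pj}\|i-j\|^2=2sa-2\Big\|\sum_{i\in A_p}x_{pi}(i-p)\Big\|^2\le2sa .$$
So the inner sum for $p$ is at most $sa\big(1-\alpha+\frac{2\zeta\alpha}{\alpha-1}\big)$, which is nonpositive by (7). ∎

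### 4.4 The number of facilities

Let $N=|O|+\sum_{i\in A}y_i$ and $V=\sum_{i\in A}y_i(1-y_i)$.

**Lemma 8.** The following hold:
$$\mathcal D[\Delta V]\le-V,\qquad \mathcal D[\Delta N]\le V/J,\qquad \mathcal D[(\Delta N)^2]\le2JV .$$

*Proof.* By (9), each $i\in A$ is closed at total rate $1-y_i$. It is opened at rate at least $y_i$. So it leaves $A$ at rate at least 1, which gives the first bound.

By (9) we also have $\sum_jK_j+\sum_iy_i\kappa_{i0}=V$. Hence
$$\mathcal D[\Delta N]=\sum_j\lambda_j(1-y_j)-V=\sum_j(1-y_j)K_j/J\le V/J .$$

When $j$ opens, let $Z$ be the total $y$-mass that is closed. Then $\mathbb EZ=K_j/\lambda_j\le J$. By independence and $y_i\le 1$,
$$\mathbb EZ^2\le(\mathbb EZ)^2+\mathbb EZ\le(J+1)K_j/\lambda_j .$$
For this move, $(\Delta N)^2=(1-y_j-Z)^2\le(1-y_j)+Z^2$. Therefore
$$\mathcal D[(\Delta N)^2]\le\sum_j\lambda_j(1-y_j)+(J+1)\sum_jK_j+\sum_iy_i\kappa_{i0}\le2V+(J+1)V\le2JV. \qquad∎$$

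### 4.5 Proof of Theorem 6

Let $N_0\le1+\sum_iy_i$ be the initial value of $N$. Define
$$\varphi(t)=\begin{cases}0& t\le0,\\ t^2/(2J^2)&0\le t\le J^2,\\ t-J^2/2& t\ge J^2.\end{cases}$$
Then $\varphi(t)\ge(t-J^2/2)^+$ and $0\le\varphi'\le1$, and $\varphi'$ is $J^{-2}$-Lipschitz. Put $\eta=\delta JL/(2V_0)$ and
$$\Psi=\Phi+\eta\big(\varphi(N-N_0)+2V/J\big).$$
Initially $\Psi\le(\alpha+\delta)L$. For every outcome of every move,
$$\Delta\Psi\le\Xi:=\Delta\Phi+\eta\Big(\varphi'(N-N_0)\,\Delta N+\frac{(\Delta N)^2}{2J^2}+\frac{2\Delta V}J\Big).$$
Lemmas 7 and 8 give $\mathcal D[\Xi]\le\eta\,(V/J+V/J-2V/J)=0$.

While $A\ne\emptyset$, the total rate is positive, so some move has $\mathbb E[\Xi\mid\text{move}]\le0$. Once the move is fixed, the new set $O$ is fixed. The changes ΔΦ, ΔN and ΔV are then explicit affine functions of the independent closing indicators, so Ξ is an explicit polynomial of degree at most two in them. We can therefore find such a move and fix its indicators one at a time by conditional expectations. This yields an outcome with $\Xi\le0$, which we perform.

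Each move shrinks $A$, so the process stops after at most $|F|$ moves. All numbers in a move are computed afresh from the input and the sets $O,A$, so they have polynomial bit length.

At the end,
$$\operatorname{cost}(O)+\eta\,\varphi(|O|-N_0)\le(\alpha+\delta)L .$$
This gives the cost bound. It also gives $\varphi(|O|-N_0)\le4L/\eta=\delta V_0$. Hence
$$|O|\le N_0+J^2/2+\delta V_0\le\sum_iy_i+\delta V_0+33\,\delta^{-4}. \qquad∎$$

## 5. At most k centers: proof of Theorem 2

Let $\mathrm{opt}_j$ be the optimal cost with at most $j$ centers anywhere in $\mathbb R^d$, and set $\mathrm{opt}_0=\infty$. Put $\Theta=\mathrm{opt}_k$. The cases $k=1$ and $\Theta=0$ are trivial, so assume $k\ge2$ and $\Theta>0$.

Let $r\in\{1,\dots,k\}$ be the least integer with $\mathrm{opt}_{k-r}>2\Theta$. Thus
$$\mathrm{opt}_{k-r+1}\le2\Theta<\mathrm{opt}_{k-r}. \tag{10}$$
The right inequality will give an LP solution with $V_0=O(r)$. The left one will let us delete $\varepsilon r$ surplus centers cheaply.

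Fix $\varepsilon=10^{-5}$. Compute a Λ-approximate solution $S$ with $|S|\le k$, and its nearest-center clusters $B_s$ for $s\in S$. Let $S_0$ be the set of centroids of the nonempty clusters $B_s$. Let $F$ consist of $S_0$ and the means of all multisets of $1/\varepsilon$ input points. The set $F$ has polynomial size.

For every nonempty subset of $P$, some point of $F$ serves it at cost at most $1+\varepsilon$ times the cost of its centroid [13]. To see this, sample $1/\varepsilon$ of its points independently in proportion to their weights. By the centroid identity, their mean achieves this factor in expectation.

**Lemma 9.** There is a constant $K\ge1$, depending only on ε and Λ, such that some $T'\subseteq F$ satisfies
$$|T'|\le k,\qquad \operatorname{cost}(T')\le(1+2\varepsilon)\Theta,\qquad |T'\triangle S_0|\le Kr .$$

*Proof.* Let $T$ be an optimal solution. Since $\Theta>0$, it has $k$ distinct centers, and each $t\in T$ is the centroid of its nonempty nearest-center cluster $C_t$. Let $W_t=w(C_t)$ and $D_t=\operatorname{dist}(t,T\setminus\{t\})$.

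*Few centers are cheap to delete.* We claim that fewer than $3r$ centers have $W_tD_t^2\le\Theta/r$. Join each center to one nearest other center. Every subgraph of this graph has at most as many edges as vertices, so the graph is 3-colorable.

If the claim failed, $r$ such centers would share a color. Delete them and send each of their clusters to the chosen neighbor, which is not deleted. By the centroid identity, the cost rises by at most $r\cdot\Theta/r=\Theta$. This contradicts (10).

*Matching $T$ with $S$.* Put
$$e_p=\operatorname{dist}(p,T)^2+\operatorname{dist}(p,S)^2,\qquad e(U)=\sum_{p\in U}w_pe_p .$$
Then $e(P)\le(\Lambda+1)\Theta$, and
$$p\in C_t\cap B_s\ \Longrightarrow\ \|t-s\|^2\le2e_p . \tag{11}$$
Let $\xi=\varepsilon/(256(\Lambda+1))$ and $n_0=3r+(\Lambda+1)r/\xi$. Call $t$ *good* if $W_tD_t^2>\Theta/r$ and $e(C_t)\le\xi\Theta/r$. At most $n_0$ centers are not good.

For a good $t$, some $p\in C_t$ has $e_p<\xi D_t^2$. By (11), the open ball of radius $D_t/2$ about $t$ contains a center of $S$. These balls are disjoint and $|S|\le k$, so at most $n_0$ of them contain two or more centers of $S$. Also, at most $n_0$ centers $s\in S$ have $e(B_s)>\xi\Theta/r$.

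Call a good center $t$ *matched* if its ball contains exactly one center $s=s(t)$ of $S$, and $e(B_s)\le\xi\Theta/r$. All but at most $3n_0$ centers of $T$ are matched, and their partners $s(t)$ are distinct.

*Matched clusters have close centroids.* Let $t$ be matched and $s=s(t)$. If $p\in C_t\triangle B_s$, then the centers serving $p$ in $T$ and in $S$ are at least $D_t/2$ apart. So $e_p\ge D_t^2/8$ by (11), and
$$w(C_t\triangle B_s)\le\frac{8\,(e(C_t)+e(B_s))}{D_t^2}\le16\xi W_t .$$
In particular, $I=C_t\cap B_s$ has weight at least $W_t/2$.

Write $g(U)$ for the centroid of $U$. For $U\in\{C_t,B_s\}$ we have
$$w(I)\big(g(I)-g(U)\big)=-\sum_{p\in U\setminus I}w_p\big(p-g(U)\big),\qquad \sum_{p\in U}w_p\|p-g(U)\|^2\le e(U).$$
Cauchy–Schwarz gives $w(I)^2\|g(I)-g(U)\|^2\le16\xi W_t\,e(U)$. Hence $W_t\|g(I)-g(U)\|^2\le64\xi\,e(U)$, and therefore
$$W_t\|t-g(B_s)\|^2\le128\,\xi\,\big(e(C_t)+e(B_s)\big).$$

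*The solution $T'$.* Replace every matched $t$ by $g(B_{s(t)})\in S_0$. By the centroid identity, this adds at most $256\,\xi\,e(P)\le\varepsilon\Theta$ to the cost. Replace every other $t$ by a point of $F$ that serves $C_t$ within a factor $1+\varepsilon$. This adds at most $\varepsilon\Theta$.

The resulting set $T'$ has $|T'\setminus S_0|\le3n_0$ and $|S_0\setminus T'|\le3n_0$. So we may take $K=18+6(\Lambda+1)/\xi$. ∎

**Lemma 10.** Every center set $O$ with $|O|>k$ contains a center $o$ such that
$$\operatorname{cost}(O\setminus\{o\})+6\Theta\le(1+2/r)\big(\operatorname{cost}(O)+6\Theta\big).$$

*Proof.* By (10), there is a set $U$ of at most $k-r+1$ centers with cost at most $2\Theta$. Let $O'\subseteq O$ consist of one nearest center of $O$ for each point of $U$. Then $|O\setminus O'|\ge r$. By the triangle inequality,
$$\operatorname{dist}(p,O')^2\le\big(2\operatorname{dist}(p,U)+\operatorname{dist}(p,O)\big)^2\le6\operatorname{dist}(p,U)^2+3\operatorname{dist}(p,O)^2 .$$
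Deleting a center $o\in O\setminus O'$ affects only its own cluster, which can be sent to $O'$. Summed over all choices of $o$, the increases in cost are at most $12\Theta+2\operatorname{cost}(O)$. The smallest increase is at most a $1/r$ fraction of this. ∎

**The algorithm.** Put $\delta=\varepsilon/(2K)$ and $r_0=66\,\delta^{-4}/\varepsilon$. Both are constants. For each guess $r\in\{1,\dots,k\}$, run the applicable branch below. Return the cheapest solution found.

1. If $r\le r_0$, enumerate all nonempty sets $T'\subseteq F$ with $|T'|\le k$ and $|T'\triangle S_0|\le Kr$.
2. If $r>r_0$, minimize $\sum_{p,i} w_px_{pi}d_{pi}$ subject to (8) and
$$\sum_{i\in F}y_i\le k,\qquad \sum_{i\in S_0}(1-y_i)+\sum_{i\in F\setminus S_0}y_i\le Kr .$$
Round the solution by Theorem 6. Then, while more than $k$ centers remain, delete the center whose removal increases the cost least.

The LP is always feasible, since one can open $S_0$. Every branch is deterministic, runs in polynomial time, and produces at most $k$ centers.

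**Analysis.** Consider the correct guess of $r$. If $r\le r_0$, Lemma 9 shows that the enumeration finds a solution of cost at most $(1+2\varepsilon)\Theta$.

If $r>r_0$, Lemma 9 shows that the LP value is at most $(1+2\varepsilon)\Theta$. Since $y_i(1-y_i)\le\min(y_i,1-y_i)$, the last LP constraint gives $V_0\le Kr$. Theorem 6 then yields a set $O$ with
$$\operatorname{cost}(O)\le(\alpha+\varepsilon)(1+2\varepsilon)\Theta,\qquad |O|\le k+\delta Kr+33\,\delta^{-4}\le k+\varepsilon r .$$
At most $\varepsilon r$ deletions follow. By Lemma 10, the final cost is at most
$$\Big(e^{2\varepsilon}\big((\alpha+\varepsilon)(1+2\varepsilon)+6\big)-6\Big)\Theta<2.65\,\Theta ,$$
using $\alpha=2.649$ and $\varepsilon=10^{-5}$. This proves Theorem 2. ∎

Corollary 3 follows from Theorem 1 with $\rho=2.65$.
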